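\documentclass[11pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{thmR}{Theorem R}
\newtheorem*{thmBBV}{Theorem BBV}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\ve}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\Leb}{\mathrm{Leb}}

\begin{document}
\title{\bf A transference principle for linear forms on manifolds and the Duffin--Schaeffer theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\cM\subset\R^n$ be a manifold of dimension at least two whose hyperplane sections are non-degenerate. We prove that, for a completely arbitrary function $\Psi$ on $\Z^n$, if almost every linear form is $\Psi$-approximable then so is almost every linear form on $\cM$. The same holds for systems of linear forms on products of such manifolds. This yields the Duffin--Schaeffer theorem for linear forms on $\cM$. We also obtain inhomogeneous theorems with arbitrary targets, and Hausdorff measure counterparts. The main tool is a power-saving bound for tangencies between plane curves, which is proved by an entropy argument.
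\end{abstract}

\section{Introduction}

Our aim is to carry the divergence half of the Khintchine--Groshev theory from Euclidean space to submanifolds, assuming nothing at all about the approximating function.

Let $n\ge2$ and $m\ge1$. Regard $x\in\R^{nm}$ as a matrix with columns $x_1,\dots,x_m\in\R^n$, so that $qx=(q\cdot x_1,\dots,q\cdot x_m)$ for $q\in\Z^n$. We write $\|\cdot\|$ for the supremum distance to $\Z^m$, and $|\cdot|$ for both the Euclidean norm and Lebesgue measure. A periodic set is measured in one period. Given $\Psi:\Z^n\setminus\{0\}\to[0,\infty)$, put
\[
\cA_{n,m}(\Psi):=\{x\in\R^{nm}:\|qx\|<\Psi(q)\text{ for infinitely many }q\}.
\]
The Lebesgue theory of these sets no longer needs monotonicity. Building on the theorem of Koukoulopoulos and Maynard \cite{KM}, Ram\'irez \cite{Ram} proved the Duffin--Schaeffer conjecture for linear forms.

\begin{thmR}
Suppose that
\begin{equation}\label{DS}
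\sum_{q\ne0}\left(\frac{\varphi(\gcd q)}{\gcd q}\,\Psi(q)\right)^m=\infty .
\end{equation}
Then for almost every $x\in\R^{nm}$ there are infinitely many $(p,q)\in\Z^m\times\Z^n$ with
\begin{equation}\label{DSsol}
|q\cdot x_i+p_i|<\Psi(q)\quad\text{and}\quad\gcd(p_i,q)=1\qquad(1\le i\le m).
\end{equation}
\end{thmR}

The Mass Transference Principle of Beresnevich and Velani \cite{MTP}, in the form given to it by Allen and Beresnevich \cite{AB}, converts any statement of this kind into one about Hausdorff measures, whatever $\Psi$ may be. It is natural to ask for an equally unconditional passage to manifolds.

All manifolds below are $C^\infty$, and `almost every' refers to their volume measure. A submanifold of an affine space is \emph{non-degenerate} at a point if the partial derivatives of positive order of a parametrisation span all the directions of that space there. Following the work of Kleinbock and Margulis \cite{KlM}, Groshev's theorem was established on manifolds that are non-degenerate almost everywhere \cite{Ber02,BKM,BBKM}. For multivariable functions, Badziahin, Beresnevich and Velani \cite{BBV} proved the following, together with inhomogeneous and Hausdorff measure versions.

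\begin{thmBBV}
Let $\cM\subset\R^n$ be non-degenerate. Let $\Psi(q)=\psi(\max_i|q_i|^{1/v_i})$, where $\psi$ is monotonic and the $v_i>0$ have sum $n$. If $\sum_q\Psi(q)=\infty$, then almost every point of $\cM$ lies in $\cA_{n,1}(\Psi)$.
\end{thmBBV}

The proof rests on Minkowski's theorem and ubiquity, which dictate the special shape of $\Psi$. General and non-monotonic functions are raised as open problems in \cite[\S6]{BBKM} and \cite[Remark~4 and \S1.3]{BBV}. The results without monotonicity in \cite{Ber05,BD} concern convergence.

We remove every condition on $\Psi$, in exchange for a stronger condition on $\cM$. Let $\dim\cM\ge2$ and let $\xi\in\R^n$ be a unit vector. Call $\cM$ \emph{$\xi$-non-degenerate} if, for almost every $x\in\cM$, the hyperplane $x+\xi^\perp$ is transverse to $\cM$ at $x$, and its intersection with $\cM$ is non-degenerate at $x$ as a submanifold of that hyperplane. Call $\cM$ \emph{sectionally non-degenerate} if this holds for every $\xi$.

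\begin{theorem}\label{T1}
Let $\cM=\cM_1\times\dots\times\cM_m$, where each $\cM_i\subset\R^n$ is sectionally non-degenerate, and let $\Psi:\Z^n\setminus\{0\}\to[0,\infty)$ be any function. If $\cA_{n,m}(\Psi)$ has positive Lebesgue measure, then it contains almost every point of $\cM$.
\end{theorem}

\begin{remark}
The following manifolds are sectionally non-degenerate.

(a) Hypersurfaces which have two non-zero principal curvatures of the same sign almost everywhere, such as $S^{n-1}$ for $n\ge3$. Here the second fundamental form cannot vanish on a hyperplane of the tangent space.

(b) Analytic manifolds of dimension $d\ge2$ which meet every affine subspace of codimension two in dimension at most $d-2$.

(c) The smooth real points of a geometrically irreducible variety of dimension at least two which spans $\mathbb P^n$ and whose section at infinity is geometrically reduced and irreducible. In any family of parallel hyperplanes, all but finitely many sections are then reduced and irreducible, and so span their hyperplanes. By Bertini's theorem the condition at infinity holds after a generic projective transformation. In particular there are examples of dimension two in every codimension.
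\end{remark}

Theorem~\ref{T1} comes from a statement about arbitrary targets. Let
\[
\cC(\xi,\eta):=\{q\ne0:\big|q/|q|-\xi\big|<\eta\}.
\]

\begin{theorem}\label{T2}
Let $Q\subset\Z^n\setminus\{0\}$ consist of pairwise non-parallel vectors. For each $q\in Q$ let $V_q\subset\R^m$ be a $\Z^m$-periodic Borel set. Suppose that the unit vector $\xi$ satisfies
\begin{equation}\label{div}
\sum_{q\in Q\cap\cC(\xi,\eta)}|V_q|=\infty\qquad\text{for every }\eta>0,
\end{equation}
and that $\cM_1,\dots,\cM_m\subset\R^n$ are $\xi$-non-degenerate. Then almost every $x\in\cM_1\times\dots\times\cM_m$ satisfies $qx\in V_q$ for infinitely many $q\in Q$.
\end{theorem}

By compactness of the sphere, some $\xi$ satisfies \eqref{div} whenever $\sum_{q\in Q}|V_q|=\infty$.

In $\R^n$ the events $q\cdot x\in V_q$ are pairwise independent, a classical observation \cite{Spr79}. On a surface they are unions of curves, and independence is lost where the curves are nearly tangent. We show that the tangencies can be cut out at an arbitrarily small cost in measure. The method needs hyperplane sections of positive dimension, so it leaves open the case of curves. It also does not reach every non-degenerate manifold of higher dimension: for cylinders over curves, Theorem~\ref{T1} would include the case of curves.

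Section~\ref{apps} deduces Theorem~\ref{T1} and other consequences from Theorem~\ref{T2}. Section~\ref{prelim} collects preliminaries, Section~\ref{tang} treats tangencies, and Section~\ref{proof} proves Theorem~\ref{T2}.

\section{Some applications of Theorem \ref{T2}}\label{apps}

In this section $\cM$ is as in Theorem~\ref{T1}.

\subsection{Transference and the Duffin--Schaeffer theorem}

\begin{proof}[Proof of Theorem~\ref{T1}]
We prove slightly more:
\begin{equation}\label{cone}
\begin{gathered}
\text{there is $\xi$ such that, for each $\eta>0$, almost every $x\in\cM$}\\
\text{admits infinitely many solutions $q\in\cC(\xi,\eta)$.}
\end{gathered}
\end{equation}
For primitive $e\in\Z^n$, let $U_e$ be the set of $y\in\R^m$ with $\|ky\|<\Psi(ke)$ for some $k\in\N$. Let $L_e$ be the set where this holds for infinitely many $k$. By the zero-one law \cite[Theorem~1]{BV01}, $|L_e|\in\{0,1\}$.

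Suppose that some $|L_e|=1$. The map $x\mapsto ex$ is a submersion at almost every point of $\cM$, so \eqref{cone} holds with $\xi=e/|e|$.

Otherwise almost every $x\in\cA_{n,m}(\Psi)$ has $ex\in U_e$ for infinitely many $e$. Hence $\sum_e|U_e|=\infty$ by the Borel--Cantelli Lemma. From each pair $\pm e$ keep a vector with the larger value of $|U_e|$, and choose $\xi$ satisfying \eqref{div}. Theorem~\ref{T2}, applied to the retained vectors in $\cC(\xi,\eta)$, gives \eqref{cone}.
\end{proof}

\begin{corollary}
If \eqref{DS} holds, then \eqref{DSsol} has infinitely many solutions for almost every $x\in\cM$.
\end{corollary}

\begin{proof}
Start from Theorem~R and repeat the last proof, requiring the numerators in the definitions of $U_e$ and $L_e$ to be coprime to $k$. The zero-one law of \cite{BV01} covers these sets too.
\end{proof}

On spheres the transference is an equivalence.

\begin{corollary}
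Let $n\ge3$ and let $\Psi$ be arbitrary. Then $\cA_{n,m}(\Psi)$ is null or full in $(S^{n-1})^m$ according as it is null or full in $\R^{nm}$.
\end{corollary}

\begin{proof}
Only the null case remains. There every $L_e$ is null, and $\sum_e|U_e|<\infty$ by the Borel--Cantelli Lemma for pairwise independent events. The orthogonal projection of spherical measure to a line has bounded density. So the set of $x\in(S^{n-1})^m$ with $ex\in U$ has measure $O(|U|)$ for every periodic Borel set $U$. Apply this to $L_e$ and $U_e$.
\end{proof}

\subsection{Inhomogeneous and restricted approximation}

Taking the targets in Theorem~\ref{T2} to be cubes gives the following, again in the stronger form \eqref{cone}.

\begin{corollary}\label{inh}
Let $Q\subset\Z^n\setminus\{0\}$ consist of pairwise non-parallel vectors, let $y_q\in\R^m$ be arbitrary, and suppose that $\sum_{q\in Q}\Psi(q)^m=\infty$. Then almost every $x\in\cM$ satisfies $\|qx-y_q\|<\Psi(q)$ for infinitely many $q\in Q$.
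\end{corollary}

For example, $Q$ may consist of the vectors whose coordinates are distinct primes, of the primitive vectors of squares, or of the vectors $(k,k^2,\dots,k^n)$ with $k\in\N$.

\subsection{Hausdorff measures}

Let $D=\dim\cM$. Let $f$ and $g(r):=r^{m-D}f(r)$ be dimension functions, that is, left continuous, non-decreasing and tending to $0$ with $r$. Assume that $r^{-D}f(r)$ is monotonic and tends to $\infty$ as $r\to0$. Put
\[
\Theta(q):=|q|\,g\big(\Psi(q)/|q|\big)^{1/m}.
\]

\begin{theorem}\label{T3}
If $|\cA_{n,m}(\Theta)|>0$, then $\cH^f(\cA_{n,m}(\Psi)\cap\cM)=\infty$. Likewise, let $Q$ and $y_q$ be as in Corollary~\ref{inh} and suppose that $\sum_{q\in Q}\Theta(q)^m=\infty$. Then the set of $x\in\cM$ with $\|qx-y_q\|<\Psi(q)$ for infinitely many $q\in Q$ has infinite $\cH^f$-measure.
\end{theorem}

\begin{proof}
Put $y_q=0$ in the first case. We may assume that $\Psi(q)\le1$ for all large $q$, as otherwise every point is approximable. Then $\Theta(q)/|q|\to0$. Take $\xi$ from \eqref{cone}, applied to $\Theta$.

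Choose a small product chart on $\cM$ in which $z_i=\xi\cdot x_i$, $1\le i\le m$, are among the coordinates. Choose $\eta$ so that $\partial(q\cdot x_i)/\partial z_i\in[|q|/2,2|q|]$ on the chart for $q\in\cC(\xi,\eta)$. Fix the other $D-m$ coordinates, and let $z_{p,q}$ be the solution of $qx+p=y_q$ in this slice, when it exists.

By Fubini's theorem, in almost every slice the limsup of the supremum norm balls $B(z_{p,q},2\Theta(q)/|q|)$ has full measure. The Mass Transference Principle (\cite{MTP}, or \cite[Theorem~1]{AB} with $l=0$) says that if the limsup of the balls $B(z_j,\tilde g(r_j)^{1/m})$ has full measure in a ball of $\R^m$, where $r_j\to0$ and $r^{-m}\tilde g(r)$ is monotonic, then the limsup of the $B(z_j,r_j)$ has full $\cH^{\tilde g}$-measure there. Use it with $\tilde g(r)=2^mg(2r)\le4^mg(r)$. The limsup of the balls $B(z_{p,q},\Psi(q)/(2|q|))$ then has infinite $\cH^g$-measure, and it consists of approximable points.

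Finally, a Borel set has infinite $\cH^f$-measure if a positive measure family of its parallel $m$-dimensional slices have infinite $\cH^g$-measure \cite[Lemma~4]{BVsl}.
\end{proof}

\section{Preliminaries to the proof of Theorem \ref{T2}}\label{prelim}

\subsection{Entropy}

We write $H$ for Shannon entropy and $I(\,\cdot\,;\,\cdot\,)$ for mutual information, and take integer parts of vectors coordinatewise. We freely use the chain rule, the data processing inequality, and the fact that conditioning does not increase entropy. We also use that $H(A\mid C)\le H(B\mid C)+\log K$ whenever $B$ and $C$ together leave at most $K$ possibilities for $A$.

\begin{lemma}\label{power}
Let $1/\delta\in\N$, and let $\tau$ be a random element of $(\delta\Z\cap[0,1))^j$ with $H(\tau)=j\log(1/\delta)-\Delta$. Fix signs $\sigma_1,\dots,\sigma_j$ and put $\Phi(\tau)=(\sum_i\sigma_i\tau_i^r)_{1\le r\le j}$. Then
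\[
H(\fl{\Phi(\tau)/\delta})\ge j\log(1/\delta)-O_j(1+\Delta).
\]
\end{lemma}

\begin{proof}
Add to $\tau$ an independent uniform element of $[0,\delta)^j$. This changes the left side by $O(1)$, and the new law has relative entropy $\Delta$ with respect to Lebesgue measure on $[0,1]^j$. Let $P$ and $P_0$ be the densities of the images of these two measures under $\Phi$.

The Jacobian $J$ of $\Phi$ is $\pm j!\prod_{i<i'}(\tau_i-\tau_{i'})$. By B\'ezout's theorem a point has at most $j!$ preimages with $J\ne0$. Hence $\int P_0^{1+\alpha}\ll\int_{[0,1]^j}|J|^{-\alpha}<\infty$ for some $\alpha=\alpha(j)>0$. Data processing gives $\int P\log(P/P_0)\le\Delta$. Jensen's inequality then gives $\alpha\int P\log P_0\le\Delta+\log\int P_0^{1+\alpha}$. So $\int P\log P\le O(1+\Delta)$. By Jensen's inequality on each $\delta$-cube, the entropy in question is at least $j\log(1/\delta)-\int P\log P$.
\end{proof}

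\subsection{Sublevel sets}

\begin{lemma}\label{sub}
Let $r\ge1$. Suppose that $\phi:[0,1]\to\R$ has $C^{r+1}$ norm $O(1)$ and that $\max_{0\le i\le r}|\phi^{(i)}(u)|\gg1$ for all $u$. Then $\phi$ has $O(1)$ zeros, and $|\{|\phi|\le\theta\}|\ll\theta^{1/r}$ for all $\theta>0$.
\end{lemma}

This is standard. Cut $[0,1]$ into $O(1)$ intervals, on each of which one derivative is bounded away from zero. Then use Rolle's theorem and van der Corput's sublevel set estimate.

\section{The tangency lemma}\label{tang}

Tangencies between plane curves were estimated by Wolff \cite{Wolff} for circles, by Pramanik, Yang and Zahl \cite{PYZ} for $C^2$ families, and by Zahl \cite{Zahl} for contact of higher order. The resulting Kakeya-type inequalities lose a small power of the scale, which a Borel--Cantelli argument cannot afford. We need a power saving for arbitrary measures on curves, and we prove it directly. The bipartite setting is Wolff's. The alternating chain below is modelled on Christ's method of refinements \cite{Christ}, and summing entropy over scales is in the spirit of Hochman and Shmerkin \cite{HS}.

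Fix $k\ge2$ and $C\ge1$. Let $\cF$ be the set of functions on $[0,1]$ with $C^{k+1}$ norm at most $C$. Call $\gamma,\beta\in\cF$ \emph{separated} if
\[
\max_{0\le i\le k}|\gamma^{(i)}(u)-\beta^{(i)}(u)|\ge1/C\qquad\text{for all }u.
\]
In this section implied constants depend only on $k$ and $C$.

\subsection{Tangent curves have many jets}

\begin{lemma}\label{ent}
There is $\ve>0$ such that, for all sufficiently small $\theta$, no random triple $(u,\gamma,\beta)\in[0,1)\times\cF\times\cF$ has all of the following properties.
\begin{enumerate}
\item[\rm(i)] The laws of $(u,\gamma)$ and $(u,\beta)$ are at most $\theta^{-\ve}\Leb\times\mu$ and $\theta^{-\ve}\Leb\times\nu$, for some probability measures $\mu$ and $\nu$.
\item[\rm(ii)] Almost surely $\gamma$ and $\beta$ are separated, and $G=\gamma-\beta$ satisfies $|G(u)|\le C\theta^2$ and $|G'(u)|\le C\theta$.
\item[\rm(iii)] Given $u$, the pair $(\fl{\gamma(u)/\theta^2},\fl{\gamma'(u)/\theta})$ takes at most $\theta^{-11/4}$ values.
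\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that such a triple exists. Let $b$ be a large integer, to be chosen in terms of $k$ and $C$. Put $\delta=b^{-k}$ and $L=\log(1/\theta)$. Implied constants do not depend on $b$.

\medskip\noindent\emph{Step 1: the scales.}
Round each $G^{(i)}(u)/i!$, $1\le i\le k$, to $0$ if its modulus is below $\theta^3$, and otherwise to a number $\pm(1+\delta)^r$ with $r\in\Z$. There are $O(L/\delta)^k\le\theta^{-\ve}$ outcomes. Condition on the most likely one. Then (i) holds with $2\ve$ in place of $\ve$, (ii) and (iii) persist, and there are constants $a_i$ with
\begin{equation}\label{ai}
|G^{(i)}(u)/i!-a_i|\le\delta|a_i|+\theta^3\qquad(1\le i\le k).
\end{equation}
By (ii), $\max_i|a_i|\asymp1$ and $|a_1|\ll\theta$. For $\ell\ge0$ put
\[
\rho_\ell=b^{-\ell},\qquad h_\ell=\max_{1\le i\le k}|a_i|\rho_\ell^i,\qquad u_\ell=\rho_\ell\fl{u/\rho_\ell}.
\]
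Thus $h_\ell\gg\rho_\ell^k$ and $\delta h_\ell\le h_{\ell+1}\le h_\ell/b$. Let $N$ be least with $h_N\le\theta^2$. Since $h_\ell\ll\theta\rho_\ell$ when $\rho_\ell\le\theta$, we have
\begin{equation}\label{N}
\rho_N\gg\theta/b,\qquad N\le L/\log b+O(1).
\end{equation}

Let $d_\ell(\gamma)=\log b-H(u_{\ell+1}\mid u_\ell,\gamma)\ge0$, and define $d_\ell(\beta)$ likewise. The sum $\sum_{\ell<r}d_\ell(\gamma)=r\log b-H(u_r\mid\gamma)$ is at most the relative entropy of the law of $(u,\gamma)$ with respect to $\Leb\times\mu$, and so is at most $2\ve L$. For the same reason $I(u;\gamma)\le2\ve L$. Put $\Delta_\ell=\sum_{r=\ell}^{\ell+k-1}(d_r(\gamma)+d_r(\beta))$. Then
\begin{equation}\label{Delta}
\sum_\ell\Delta_\ell\ll\ve L,\qquad I(\gamma;u_{\ell+1}\mid u_\ell)\le\Delta_\ell .
\end{equation}

For $\zeta\in\cF$, let $Z_\ell(\zeta)\in\R^{k+1}$ be the coefficient vector of the Taylor polynomial of degree $k$ of $X\mapsto\zeta(u_\ell+\rho_\ell X)/h_\ell$ at $0$. Write $Z_\ell=Z_\ell(\gamma)$. Its $i$th coordinate is $O(\rho_\ell^i/h_\ell)$. We compare
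\[
e_\ell=H(\fl{Z_\ell}\mid u_\ell)\qquad\text{with}\qquad m_\ell=\sum_{i=0}^k\log^+(\rho_\ell^i/h_\ell).
\]
We shall repeatedly use the following consequence of Taylor's theorem.
\begin{itemize}
\item[$(*)$] Moving the base point from $u_\ell$ to $u_\ell+a\rho_\ell$, where $0\le a\le1$, changes $Z_\ell(\zeta)$ by the substitution $X\mapsto X+a$, up to an error $O(\rho_\ell^{k+1}/h_\ell)=O(\rho_\ell)$.
\end{itemize}
This substitution and its inverse are bounded linear maps, and they preserve degrees.

Call $\ell<N$ \emph{regular} if $\rho_\ell\le\delta$, $\theta^2\le\delta h_\ell$, and there is $j\in\{1,\dots,k\}$ such that $|a_i|\rho_\ell^i\le\delta h_\ell$ for all $i\ne j$. The ratio of two non-zero terms $|a_i|\rho_\ell^i$ changes monotonically, by a factor of at least $b$ at each step. So only $O(1)$ indices $\ell<N$ are irregular. We shall prove that
\begin{equation}\label{step}
e_{\ell+1}-m_{\ell+1}\ge e_\ell-m_\ell-
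\begin{cases}O(1+\Delta_\ell)&\text{if $\ell$ is regular},\\ O(\log b)&\text{in any case.}\end{cases}
\end{equation}
The second bound is immediate. Indeed, $u_\ell$ and $\fl{Z_{\ell+1}}$ leave $b^{O(1)}$ possibilities for $u_{\ell+1}$ and $\fl{Z_\ell}$, and $m_{\ell+1}-m_\ell=O(\log b)$.

\medskip\noindent\emph{Step 2: an alternating chain.}
Let $\ell$ be regular, with dominant index $j$. Then $h_{\ell+1}=b^{-j}h_\ell$. Put $\tau=(u_{\ell+k}-u_\ell)/\rho_\ell\in\delta\Z\cap[0,1)$. By (ii), \eqref{ai} and $(*)$,
\begin{equation}\label{diff}
Z_\ell(\gamma)-Z_\ell(\beta)=\operatorname{sgn}(a_j)(X-\tau)^j+O(\delta).
\end{equation}

We build random functions $\zeta_0,\dots,\zeta_j$, keeping $u_\ell$ fixed. Give $(u_\ell,\zeta_0)$ the law of $(u_\ell,\gamma)$ if $j$ is even, and that of $(u_\ell,\beta)$ if $j$ is odd. If $\zeta_{i-1}$ is a copy of $\gamma$, draw $(\tau_i,\zeta_i)$ from the conditional law of $(\tau,\beta)$ given $u_\ell$ and $\gamma=\zeta_{i-1}$, with no further dependence on the past. If $\zeta_{i-1}$ is a copy of $\beta$, exchange the roles of $\gamma$ and $\beta$. Then $(u_\ell,\zeta_j)$ has the law of $(u_\ell,\gamma)$, and
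\[
H(\tau_1,\dots,\tau_j\mid u_\ell,\zeta_0)\ge\sum_{i=1}^jH(\tau_i\mid u_\ell,\zeta_{i-1})\ge j\log(1/\delta)-j\Delta_\ell .
\]
By \eqref{diff}, there are fixed signs $\sigma_i$ such that
\begin{equation}\label{chain}
Z_\ell(\zeta_j)=Z_\ell(\zeta_0)+\sum_{i=1}^j\sigma_i(X-\tau_i)^j+O(\delta).
\end{equation}

Split a vector $Z\in\R^{k+1}$ into $Z^-$, the coefficients of degree less than $j$, and $Z^+$, the rest. Put $Y(Z)=(\fl{Z^-},\fl{Z^+/\delta})$. In the sum in \eqref{chain}, the coefficients of degree at least $j$ are constant. The others are fixed non-zero multiples of the coordinates of $\Phi(\tau_1,\dots,\tau_j)$. Hence $(u_\ell,\zeta_0)$ leaves $O(1)$ possibilities for $Y(Z_\ell(\zeta_j))$. On the other hand Lemma~\ref{power}, applied conditionally and averaged, gives
\[
H(\fl{Z_\ell(\zeta_j)/\delta}\mid u_\ell,\zeta_0)\ge j\log(1/\delta)-O(1+\Delta_\ell).
\]
Add $Y(Z_\ell(\zeta_j))$ to the conditioning, at a cost of $O(1)$, and then remove $\zeta_0$. We obtain
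\begin{equation}\label{full}
H(\fl{Z_\ell/\delta}\mid u_\ell,Y(Z_\ell))\ge j\log(1/\delta)-O(1+\Delta_\ell).
\end{equation}

\medskip\noindent\emph{Step 3: passing to the next scale.}
By \eqref{Delta}, we may condition on $u_{\ell+1}$ in place of $u_\ell$ in \eqref{full}. Let $\tilde Z$ be the Taylor vector of $X\mapsto\gamma(u_{\ell+1}+\rho_\ell X)/h_\ell$. By $(*)$, given $u_{\ell+1}$, the vectors $\fl{Z_\ell/\delta}$ and $\fl{\tilde Z/\delta}$ determine each other up to $O(1)$ possibilities. The same is true of $Y(Z_\ell)$ and $Y(\tilde Z)$, and of $\fl{Z_\ell}$ and $\fl{\tilde Z}$. Therefore
\begin{align}
H(\fl{\tilde Z/\delta}\mid u_{\ell+1},Y(\tilde Z))&\ge jk\log b-O(1+\Delta_\ell),\label{a}\\
H(\fl{\tilde Z}\mid u_{\ell+1})&\ge e_\ell-O(1+\Delta_\ell).\label{b}
\end{align}

The $i$th coordinate of $Z_{\ell+1}$ is $b^{j-i}$ times that of $\tilde Z$. So $Y(\tilde Z)$ and $\fl{Z_{\ell+1}^-}$ leave at most $\prod_{i<j}b^{k-(j-i)}$ possibilities for $\fl{\tilde Z/\delta}$. Since $\fl{\tilde Z}$ is a function of $Y(\tilde Z)$, \eqref{a} gives
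\[
H(\fl{Z_{\ell+1}^-}\mid u_{\ell+1},\fl{\tilde Z})\ge\sum_{i<j}(j-i)\log b-O(1+\Delta_\ell).
\]
Add \eqref{b}, noting that $\fl{Z^-_{\ell+1}}$ determines $\fl{\tilde Z^-}$. This yields
\[
H(\fl{Z_{\ell+1}^-},\fl{\tilde Z^+}\mid u_{\ell+1})\ge e_\ell+\sum_{i<j}(j-i)\log b-O(1+\Delta_\ell).
\]
For $i<j$, the $i$th term of $m_{\ell+1}$ exceeds that of $m_\ell$ by at most $(j-i)\log b$. For $i\ge j$, it falls short of it by
\[
\kappa_i=\min\{(i-j)\log b,\ \log^+(\rho_\ell^i/h_\ell)\},
\]
and $\fl{Z_{\ell+1}}$ leaves $O(e^{\kappa_i})$ possibilities for the $i$th coordinate of $\fl{\tilde Z}$. This proves \eqref{step}.

\medskip\noindent\emph{Step 4: the contradiction.}
We have $e_0-m_0\ge-O(1)$. Sum \eqref{step}, and use \eqref{N}, \eqref{Delta} and $I(u;\gamma)\le2\ve L$. We get
\begin{equation}\label{low}
H(\fl{Z_N}\mid u)\ge m_N-O(L/\log b+\ve L+\log b).
\end{equation}
By $(*)$ we may replace $Z_N$ here by the vector with coordinates $\gamma^{(i)}(u)\rho_N^i/(i!\,h_N)$. The pair in (iii) confines its first two coordinates to intervals of lengths $\theta^2/h_N\ge1$ and $\theta\rho_N/h_N\gg1/b$. Bounding the other coordinates trivially, we find
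\[
H(\fl{Z_N}\mid u)\le\tfrac{11}4L+m_N-3L+O(\log b).
\]
This contradicts \eqref{low} if we first take $b$ large and $\ve$ small, and then take $\theta$ small.
\end{proof}

\subsection{Cutting out the tangencies}

\begin{lemma}[Tangency lemma]\label{TL}
There is $c>0$ such that the following holds for all sufficiently small $\theta\in2^{-\N}$. Let $\mu,\nu$ be probability measures on $\cF$ such that $\mu\times\nu$-almost every pair is separated. Then there are Borel sets $X,Y\subset[0,1)\times\cF$ with
\[
(\Leb\times\mu)(X)+(\Leb\times\nu)(Y)\ll\theta^c
\]
and with the following property. The pairs $(\gamma,\beta)$ for which some $u\in[0,1)$ satisfies
\[
\gamma(u)=\beta(u),\qquad|\gamma'(u)-\beta'(u)|\le\theta,\qquad(u,\gamma)\notin X,\qquad(u,\beta)\notin Y
\]
lie in a set of $\mu\times\nu$-measure $O(\theta^{5/4})$.
\end{lemma}

\begin{proof}
A \emph{cell} is a pair $R=(u_0,z)$ with $u_0\in\theta\Z\cap[0,1)$ and $z\in\Z^2$. Put $J_R=[u_0,u_0+\theta)$, and write $\gamma\in R$ if $(\fl{\gamma(u_0)/\theta^2},\fl{\gamma'(u_0)/\theta})=z$. Suppose that $\gamma\in R$ meets $\beta$ at a point of $J_R$, with slopes differing by at most $\theta$. Then $\beta\in R+z':=(u_0,z+z')$ for one of $O(1)$ vectors $z'$. It suffices to treat each $z'$ separately and take unions.

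Put $\mu_R=\mu\{\gamma\in R\}$ and $\nu_R=\nu\{\beta\in R+z'\}$, so that $\sum_R\mu_R=\sum_R\nu_R=1/\theta$. Call $R$ \emph{heavy} if $\max(\mu_R,\nu_R)>\theta^{9/4}$. For heavy $R$, put $J_R\times\{\gamma\in R\}$ into $X$ if $\mu_R\le\nu_R$, and otherwise put $J_R\times\{\beta\in R+z'\}$ into $Y$. The surviving pairs come from the other cells, for which $\sum\mu_R\nu_R\le\theta^{5/4}$.

It remains to bound $\theta\sum_{R\text{ heavy}}\min(\mu_R,\nu_R)$. A heavy cell with $\min(\mu_R,\nu_R)\le\theta^{5/2}$ has $\min(\mu_R,\nu_R)\le\theta^{1/4}(\mu_R+\nu_R)$. Such cells contribute at most $2\theta^{1/4}$.

Let $P$ be the contribution of the remaining cells, and suppose that $P>0$. There are at most $\theta^{-5/2}$ of them for each $u_0$. Choose one of them with probability $\theta\min(\mu_R,\nu_R)/P$. Then draw $u$ uniformly from $J_R$, draw $\gamma$ from $\mu$ conditioned on $R$, and draw $\beta$ from $\nu$ conditioned on $R+z'$.

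The laws of $(u,\gamma)$ and $(u,\beta)$ are at most $P^{-1}\Leb\times\mu$ and $P^{-1}\Leb\times\nu$. By Taylor's theorem, property (ii) of Lemma~\ref{ent} holds after enlarging $C$. Also, given $u$, the pair in (iii) takes $O(\theta^{-5/2})$ values. So (i) must fail, and $P<\theta^\ve$.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{proof}

\subsection{Reduction to one linear form on a surface}

Assume the theorem for $m=1$. Let $\phi_q:\R\to[0,1]$ be periodic Borel functions whose means satisfy \eqref{div} in place of $|V_q|$. We claim that
\begin{equation}\label{weighted}
\sum_{q\in Q\cap\cC(\xi,\eta)}\phi_q(q\cdot x_1)=\infty\quad\text{for all $\eta>0$ and almost every $x_1\in\cM_1$.}
\end{equation}
Take independent uniform variables $r_q\in[0,1]$ and consider the targets $\{\phi_q>r_q\}$. Their measures are bounded independent variables with means $\int_0^1\phi_q$, so they almost surely satisfy \eqref{div}. Apply the theorem in each cone $\cC(\xi,1/i)$, $i\in\N$, and use Fubini's theorem. For almost every $x_1$, we find that almost surely $\phi_q(q\cdot x_1)>r_q$ for infinitely many $q$ in each cone. The Borel--Cantelli Lemma now gives \eqref{weighted}.

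For general $m$, let $\phi_q(y)$ be the measure of the fibre of $V_q$ over the first coordinate $y$. By \eqref{weighted}, for almost every $x_1$ the fibres over $q\cdot x_1$ satisfy \eqref{div}. The theorem follows by induction on $m$.

So let $m=1$, $\cM=\cM_1$ and $d=\dim\cM$. It suffices to work near a point at which the condition defining $\xi$-non-degeneracy holds. Translating $\cM$ and the targets, we take this point to be $0$. Choose a parametrisation $F(z,y)$, with $z\in\R^{d-1}$, such that $F(0)=0$ and $\xi\cdot F(z,y)=y$. For some $l$, the $z$-derivatives of $F$ at $0$ of orders $1,\dots,l$ span $\xi^\perp$.

If $d>2$ we use Sprind\v zuk's fibering idea \cite{Spr80}. Let $\pi(u)=(u^{N_1},\dots,u^{N_{d-1}})$, where $N_i=N_0+(l+1)^i$ and $N_0$ is large. The substitution $z=\pi(u)$ sends the monomials of degree at most $l$ to distinct powers of $u$, and all other monomials to higher powers. So the $n-1$ components of $\partial_uF(\pi(u),0)\in\xi^\perp$ have linearly independent Taylor series at $0$. Their Wronskian therefore has a non-zero derivative of some order at $0$.

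By continuity, for all small $(z,y)$ the Wronskian of $\partial_uF(z+\pi(u),y)$ has finitely many zeros in a fixed interval $(0,u^*)$. Hence each surface $(u,y)\mapsto F(z+\pi(u),y)$ is $\xi$-non-degenerate. The theorem for these surfaces and Fubini's theorem give the theorem near $0$. From now on $d=2$.

\subsection{The family of curves}

Write the parametrisation as $F(u,y)$, and take $k\ge2$ such that the vectors $\partial_u^iF(0)$, $1\le i\le k$, span $\xi^\perp$. For small $\omega=(w,s)\in\xi^\perp\times\R$, the equation
\[
(\xi+w)\cdot F(u,y)=y+w\cdot F(u,y)=s
\]
defines a smooth function $y=\gamma_\omega(u)$. For $v\in\xi^\perp$ put
\[
\phi_{v,\omega}(u)=\frac{d}{du}\,v\cdot F(u,\gamma_\omega(u)).
\]

The derivative of $\omega\mapsto\gamma_\omega$ at $0$ sends $(w,s)$ to $s-w\cdot F(u,0)$. So the map $\omega\mapsto(\gamma_\omega^{(i)}(0))_{0\le i\le k}$ is an immersion at $0$. Likewise $v\mapsto(\phi_{v,0}^{(i)}(0))_{0\le i<k}$ is injective. Restrict $u$ to a small interval centred at $0$, and rescale this interval to $[0,1]$. By continuity there is $\sigma>0$ such that, for all parameters with $|w|\le\sigma/2$ and $|s|\le\sigma$, and all $u\in[0,1]$,
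\begin{align}
\|\gamma_\omega-\gamma_{\omega'}\|_{C^{k+1}}&\ll|\omega-\omega'|\ll\max_{0\le i\le k}|\gamma_\omega^{(i)}(u)-\gamma_{\omega'}^{(i)}(u)|,\label{cin}\\
\|\phi_{v,\omega}\|_{C^k}&\ll|v|\ll\max_{0\le i<k}|\phi_{v,\omega}^{(i)}(u)|.\label{phi}
\end{align}
We may also assume that $|F|\le1$ and $|w\cdot\partial_yF|\le1/2$ for $|y|\le2\sigma$. Implied constants now depend on $F$, $k$ and $\sigma$.

If $\gamma_\omega(u)=\gamma_{\omega'}(u)$, the defining equations give
\begin{equation}\label{cross}
|s-s'|\le|w-w'|,\qquad|\gamma_\omega'(u)-\gamma_{\omega'}'(u)|\asymp|\phi_{w'-w,\omega}(u)|.
\end{equation}

Write $q=(q\cdot\xi)(\xi+w_q)$ with $w_q\in\xi^\perp$. Discard all $q\in Q$ except those with $|w_q|\le\sigma/2$ and $q\cdot\xi\ge1/\sigma$. The $w_q$ are distinct, and $\sum|V_q|$ still diverges by \eqref{div}. Put
\begin{gather*}
T_q=\{s\in[-\sigma,\sigma]:(q\cdot\xi)s\in V_q\},\\
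A_q=\{(u,\gamma_{(w_q,s)}(u)):u\in[0,1),\ s\in T_q\}.
\end{gather*}
Let $\nu_q$ be one-dimensional Lebesgue measure on $\{w_q\}\times T_q$. Its mass is comparable to $|V_q|$, and area on $A_q$ is comparable to $\Leb\times\nu_q$. In $\Omega=(0,1)\times(-\sigma/2,\sigma/2)$, the set $A_q$ coincides with $\{q\cdot F\in V_q\}$. We must show that $\limsup A_q$ has full measure in $\Omega$.

Independence in $\R^n$ enters through the next lemma.

\begin{lemma}\label{flat}
If $q\ne q'$ and $r=|w_q-w_{q'}|$, then
\[
(\nu_q\times\nu_{q'})\{|s-s'|\le10r\}\ll r|V_q||V_{q'}|.
\]
\end{lemma}

\begin{proof}
For $x\in\R^n$ put $s=(\xi+w_q)\cdot x$ and $z=(w_{q'}-w_q)\cdot x/r$. These two linear forms have norms and mutual angle comparable to $1$, and they are nearly orthogonal. Also $q\cdot x=(q\cdot\xi)s$ and $q'\cdot x=(q'\cdot\xi)(s+rz)$. So the area of
\[
\{(s,z):s\in T_q,\ s+rz\in T_{q'},\ |z|\le10\}
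\]
is at most a constant times the volume of $\{x:q\cdot x\in V_q,\ q'\cdot x\in V_{q'}\}$ in a fixed cube with integer vertices. The map $x\mapsto(q\cdot x,q'\cdot x)$ is a surjective homomorphism of tori, so this volume is $O(|V_q||V_{q'}|)$. Now substitute $s'=s+rz$.
\end{proof}

\subsection{The overlap estimate}

\begin{lemma}\label{over}
For each $\eta>0$ there is $K$ with the following property. If $S\subset Q$ is finite and $\Lambda=\sum_{q\in S}|V_q|\ge1$, then there are Borel sets $E_q\subset A_q$ such that
\[
\sum_{q\in S}|A_q\setminus E_q|\le\eta\Lambda\qquad\text{and}\qquad\sum_{q,q'\in S}|E_q\cap E_{q'}|\le K\Lambda^2 .
\]
\end{lemma}

\begin{proof}
The letters $t$ and $\theta$ denote integer powers of $2$. The \emph{scale} of a pair $q\ne q'$ is the $t$ with $t<|w_q-w_{q'}|\le2t$. Each point of $A_q\cap A_{q'}$ lies on one curve $\gamma_\omega$ of $A_q$ and one curve $\gamma_{\omega'}$ of $A_{q'}$. Say that the point has \emph{type} $\theta$ if
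\[
\theta t/2<|\gamma_\omega'(u)-\gamma_{\omega'}'(u)|\le\theta t.
\]
By \eqref{phi}, \eqref{cross} and Lemma~\ref{sub}, almost every point of $A_q\cap A_{q'}$ has a type.

The map $(u,s)\mapsto(s,s')$ has Jacobian $\pm\phi_{w_{q'}-w_q,\omega}(u)$. It is $O(1)$-to-one by \eqref{cin} and Lemma~\ref{sub}. Hence any Borel set $B\subset A_q\cap A_{q'}$ of points of type $\theta$ satisfies
\begin{equation}\label{area}
|B|\ll\frac1{\theta t}\,(\nu_q\times\nu_{q'})\{(\omega,\omega'):\gamma_\omega\text{ and }\gamma_{\omega'}\text{ meet in }B\}\ll\frac{|V_q||V_{q'}|}{\theta}.
\end{equation}
The last step uses \eqref{cross} and Lemma~\ref{flat}.

Let $\theta_0<1/2$ be small. The diagonal terms $q=q'$ and the types $\theta>\theta_0$ contribute $O(\Lambda^2/\theta_0)$ to the sum of overlaps. Now fix $\theta\le\theta_0$. We shall remove from the $A_q$ sets of total area
\begin{equation}\label{cost}
O(\theta^{c'}\log^2(1/\theta)\,\Lambda),\qquad c'=\min(c,1/k),
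\end{equation}
after which the points of type $\theta$ will contribute $O(\theta^{1/4}\Lambda^2)$. Summing over $\theta\le\theta_0$, and choosing $\theta_0$ in terms of $\eta$, then proves the lemma.

Let $\lambda(q,r)$ be the sum of $|V_{q'}|$ over $q'\in S$ with $|w_{q'}-w_q|\le r$. At scale $t$, call $q$
\begin{itemize}
\item \emph{light} if $\lambda(q,2t)\le\theta^2\Lambda$;
\item \emph{concentrated} if it is not light and $\lambda(q,\theta t)>\frac12\lambda(q,10t)$;
\item \emph{active} otherwise.
\end{itemize}

We make two observations. First, each $q$ is active at only $O(\log^2(1/\theta))$ scales. Indeed, if it is active at scales $t_1,\dots,t_r$ with $10t_{i+1}\le\theta t_i$, then $\theta^2\Lambda<\lambda(q,10t_r)\le2^{1-r}\Lambda$.

Secondly, if $q$ and $q'$ are concentrated at scale $t$, then
\begin{equation}\label{conc}
|w_q-w_{q'}|\le4t\qquad\text{implies}\qquad|w_q-w_{q'}|\le2\theta t .
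\end{equation}
Otherwise the balls of radius $\theta t$ about $w_q$ and $w_{q'}$ would be disjoint, and each would carry more mass than the other.

In particular, the members of a pair of scale $t$ are not both concentrated at that scale. Three cases remain.

\medskip\noindent\emph{Case 1: one member, say $q$, is light.}
For fixed $q$, consider the largest scale of such a pair. It shows that all the partners $q'$ together have mass at most $\theta^2\Lambda$. By \eqref{area}, these pairs contribute $O(\theta\Lambda^2)$. Nothing needs to be removed.

\medskip\noindent\emph{Case 2: $q$ is active and $q'$ is concentrated.}
Fix $q$ and $t$, and choose one such partner $q_0$. By \eqref{conc}, every other one satisfies $|w_{q'}-w_{q_0}|\le2\theta t$. The function $\phi_{v,\omega}$ is linear in $v$. So, by \eqref{phi} and \eqref{cross}, every point of type $\theta$ in any of these $A_q\cap A_{q'}$ satisfies
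\[
|\phi_{w_{q_0}-w_q,\omega}(u)|\ll\theta t.
\]
Remove from $A_q$ all points satisfying this inequality. As $|w_{q_0}-w_q|>t$, Lemma~\ref{sub} bounds their area by $O(\theta^{1/k}|V_q|)$. By the first observation the total removed is within \eqref{cost}. These pairs now contribute nothing.

\medskip\noindent\emph{Case 3: both members are active.}
Fix $t$, and let $\nu^t$ be the sum of the $\nu_q$ over all $q$ active at scale $t$. Partition $\xi^\perp\times\R$ into cubes of diameter $t/4$. Call cubes $P,P'$ of positive $\nu^t$-measure \emph{linked} if they contain points $(w,s)$ and $(w',s')$ with $t<|w-w'|\le2t$ and $|s-s'|\le2t$. By \eqref{cross}, every crossing in this case comes from a linked pair. Each cube is linked to $O(1)$ others. Throughout a linked pair we have $t/2\le|w-w'|\le3t$ and $|s-s'|\le3t$.

For a linked pair, fix $\omega_0\in P$ in the support of $\nu^t$. Normalise the restrictions of $\nu^t$ to $P$ and $P'$, and push them forward by $\omega\mapsto(\gamma_\omega-\gamma_{\omega_0})/t$. By \eqref{cin}, Lemma~\ref{TL} applies to the two resulting measures with $C=O(1)$. Remove from the $A_q$ the points $(u,\gamma_\omega(u))$ which correspond to its sets $X$ and $Y$.

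Summed over linked pairs, the area removed is $O(\theta^c\sum|V_q|)$, where $q$ runs over the vectors active at scale $t$. Summed over $t$, this is within \eqref{cost}. By Lemma~\ref{TL}, the first inequality in \eqref{area}, and Lemma~\ref{flat}, the surviving points of type $\theta$ contribute
\begin{align*}
\ll\sum_t\frac{\theta^{5/4}}{\theta t}\sum_{P,P'\text{ linked}}\nu^t(P)\nu^t(P')
&\ll\theta^{1/4}\sum_t\ \sum_{t/2\le|w_q-w_{q'}|\le3t}|V_q||V_{q'}|\\
&\ll\theta^{1/4}\Lambda^2 .\qedhere
\end{align*}
\end{proof}

\subsection{Full measure}

Suppose that $\limsup A_q$ does not have full measure in $\Omega$. Then some Borel set $B\subset\Omega$ with $|B|>0$ misses $A_q$ for all large $q$. Take $\eta=|B|/100$ in Lemma~\ref{over}, and let $K$ be the resulting constant. Choose a finite union $R\subset\Omega$ of disjoint axis-parallel rectangles with
\[
|R|\ge|B|/2\qquad\text{and}\qquad K|R\setminus B|\le\eta^2.
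\]
For fixed $u$, the map $y\mapsto y+w_q\cdot F(u,y)$ has derivative in $[1/2,2]$. The period $1/(q\cdot\xi)$ of $T_q$ tends to $0$. Hence $|A_q\cap R|\ge\frac18|V_q||R|$ for all large $q$.

Since $\sum|V_q|=\infty$, there is a finite set $S$ of such large $q$ with $\Lambda\ge1$. For $q\in S$ we have $A_q\cap R\subset R\setminus B$. Lemma~\ref{over} and the Cauchy--Schwarz inequality give
\begin{align*}
\frac{|B|\Lambda}{16}\le\sum_{q\in S}|A_q\cap R|&\le\eta\Lambda+\int_{R\setminus B}\sum_{q\in S}\mathbf 1_{E_q}\\
&\le\eta\Lambda+\big(K\Lambda^2|R\setminus B|\big)^{1/2}\le\frac{|B|\Lambda}{50}.
\end{align*}
This contradiction proves Theorem~\ref{T2}.\qed

\end{document}
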